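\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{\bf The area--load law and Persson's formula for unilateral contact with a self-affine rough surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
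\maketitle

\begin{abstract}
We study frictionless unilateral contact between an elastic half-space and a rigid Gaussian surface with a power-law spectrum. The elastic interactions are kept exactly, and nothing is assumed about the contact set. For every Hurst exponent $0<H<1$, we prove that the ratio of real contact area to load has a finite positive limit at small load, and that the distribution of the contact pressure converges. The same coefficient governs the fractal limit of surfaces with a roll-off. We then prove an \textit{a priori} error estimate for Persson's formula. As $H\to1$, the relative error of this formula tends to zero uniformly in the load, and the area--load coefficient tends to $\sqrt{8/\pi}$.
\end{abstract}

\section*{Introduction}

The contact set is the least accessible unknown of the Signorini problem. The error analyses of Drouet and Hild \cite{DH} for finite elements, and of Antolin, Buffa and Fabre \cite{ABF} for isogeometric elements, control the discretization error without any hypothesis on this set. They do not describe it, and the computations of \cite{ABF} are checked against Hertz's solution, in which it is a band or a disc. Actual surfaces are rough over many decades of length. They touch on a small and very irregular set, whose area governs friction, wear and conduction. Predicting this area is one of the main purposes of computational contact mechanics.

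Since Archard \cite{Ar} and Greenwood and Williamson \cite{GW}, the area has been expected to be proportional to the load. This is the usual explanation of Amontons' law of friction. In its modern form the statement is
\begin{equation}\label{law}
A\simeq\kappa\,\frac{\bar p}{E^*\sigma}\qquad\text{for }\bar p\ll E^*\sigma ,
\end{equation}
where $A$ is the fraction of the surface in contact, $\bar p$ the mean pressure, $E^*$ the contact modulus and $\sigma$ the root mean square slope. Bush, Gibson and Thomas \cite{BGT} obtained $\kappa=\sqrt{2\pi}$ from a model of independent Hertzian contacts. Persson \cite{Pe} postulated that the local pressure diffuses, and is absorbed at zero, as finer roughness is added. This gives
\begin{equation}\label{persson}
A=\erf\Big(\frac{\sqrt2\,\bar p}{E^*\sigma}\Big),\qquad \kappa=\sqrt{8/\pi}.
\end{equation}

Neither prediction is derived from the Signorini problem. Persson's equation is obtained in complete contact \cite{MG}, and its individual assumptions are violated in simulations \cite{DPM}. A recent variant is exact for a hierarchical solid, but not for a half-space \cite{Ci}. Large computations give $\kappa$ close to $2$ \cite{HPMR,PDM}, and in \cite{PDM} they are extrapolated to a fractal limit whose existence is assumed. Other computations show no clearly linear range, and a logarithmic decrease of the area with the breadth of the spectrum \cite{YAM1,YAM2}. It is suggested in \cite{YAM1} that the coefficient $\kappa$ be abandoned. We know of no published proof that it exists.

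In this paper we prove the following for the exact half-space problem.
\begin{itemize}
\item The coefficient $\kappa$ exists for every Hurst exponent $H\in(0,1)$, for isotropic and anisotropic surfaces. The whole distribution of the pressure on the contact set converges at small load (Theorem \ref{thm:main}).
\item The same coefficient is obtained in the fractal limit for a surface with a roll-off or a long-wavelength cut-off, including at fixed $\bar p$ (Theorem \ref{thm:roll}).
\item The error of \eqref{persson} is controlled by the largest share of the slope variance that lies in one octave (Theorem \ref{thm:apriori}). As $H\to1$, the formula becomes exact in relative error at all loads, and $\kappa\to\sqrt{8/\pi}$ (Theorem \ref{thm:persson}).
\end{itemize}

The proofs rest on two facts. The surfaces that touch at a given point form a convex set, and the mean pressure is known exactly. To show that $\kappa$ exists, we add a large bump to the surface at an intermediate wavelength. The bump imposes a known local load on the finer roughness, whatever the applied load is. A martingale argument shows that, at most wavelengths, it hardly changes the statistics of the contact pressure. Two small loads can therefore be compared with the same intermediate one.

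The use of a stationarity identity to find the probability that a Gaussian process stays on one side of a barrier goes back to Molchan \cite{Mo1}. He also treated the contact set of a one-dimensional convex envelope \cite{Mo2}. Sharp asymptotics of such probabilities for fractional Brownian motion are the subject of the recent preprints \cite{Mon,FBM}, which also draw on the inequality of Harg\'e \cite{Ha} used below. The present problem differs in that contact at a point is decided by a nonlocal variational inequality in the plane.

Section \ref{sec1} introduces the contact problem and the random surfaces. Section \ref{sec2} studies the surface conditioned on contact. The small load limit is proved in Section \ref{sec3}, and Section \ref{sec4} is devoted to Persson's formula.

\begin{remark*}
The letters $c$ and $C$ denote positive constants that depend only on the numbers $H_0$ and $L$ of Assumption 1 below. They do not depend on the load, on the length scales, or on $H\in[H_0,1)$. We write $\br{x}=(1+|x|^2)^{1/2}$ and $\tau_xG=G(\cdot+x)$.
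\end{remark*}

\section{Preliminaries and notations}\label{sec1}

\subsection{Unilateral contact problem}

An isotropic elastic half-space is pressed without friction on a rigid surface of height $h:\R^2\to\R$. Let $g$ be the gap and $p$ the contact pressure, which is the opposite of the Lagrange multiplier of \cite{ABF}. Boussinesq's solution \cite{Jo} gives $p-\bar p=\frac12E^*\Lambda(h+g)$, where
$$\Lambda w(x)=(-\Delta)^{1/2}w(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\R^2}\frac{w(x)-w(x+y)}{|y|^3}\,dy .$$
We divide heights by $\sigma$ and pressures by $E^*\sigma/2$. The load becomes $q=2\bar p/(E^*\sigma)$, and the Signorini conditions read
\begin{equation}\label{signorini}
g\ge0,\qquad p=F+\Lambda g\ge0,\qquad pg=0\qquad\text{in }\R^2,
\end{equation}
with $F=q+\Lambda h$. Thus $F$ is the pressure that complete contact would require.

A function has \emph{slow growth} if it is $O(\br x^\beta)$ for some $\beta<1$. Let $F$ be smooth and of slow growth. A \emph{barrier} for $F$ is a continuous $w\ge0$ of slow growth with $F+\Lambda w\ge0$ in the sense of distributions. We call $F$ \emph{admissible} if it has a barrier.

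We use the following classical facts on the obstacle problem. If $F$ is admissible, the solutions of \eqref{signorini} in expanding discs, with $g=0$ outside, increase to the least barrier $g_F$. This function is locally $C^{1}$ with H\"older continuous gradient, $p_F=F+\Lambda g_F$ is continuous, and $(g_F,p_F)$ solves \eqref{signorini}. See \cite{Si,CSS}; the right-hand side is turned into a smooth obstacle by solving $\Lambda v=F$ locally.

We define the \emph{contact cone} and the pressure at the origin by
$$\caC=\{F\text{ admissible}:\ g_F(0)=0\},\qquad \pp(F)=p_F(0).$$
Let $P_z(y)=\frac{z}{2\pi}(z^2+|y|^2)^{-3/2}$ be the Poisson kernel. We write $P_zF$ for the convolution and set $\overline F_z=\frac1z\int_0^zP_sF(0)\,ds$.

\begin{lemma}\label{lem:det}
Let $F$ and $G$ be admissible.
\begin{enumerate}
\item[(i)] $g_{F+G}\le g_F+g_G$. If $v$ and its derivatives are bounded, then $g_{F+\Lambda v}\le g_F+2\|v\|_\infty$.
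\item[(ii)] $\caC$ is a convex cone which contains the nonnegative $F$. The function $\pp$ vanishes outside $\caC$. On $\caC$ it is concave and $0\le\pp(F)\le F(0)$.
\item[(iii)] If $G\in\caC$, then $\one_\caC(F+G)\ge\one_\caC(F)$ and $\pp(F+G)\ge\pp(F)$.
\item[(iv)] For $z>0$,
\begin{equation}\label{poisson}
0\le P_zg_F(0)\le g_F(0)+z\overline F_z,\qquad P_zp_F(0)\ge P_zF(0)-z^{-1}P_zg_F(0).
\end{equation}
\end{enumerate}
\end{lemma}

\pf For (i), use the barriers $g_F+g_G$ and $g_F+\|v\|_\infty-v$. The map $F\mapsto g_F$ is positively homogeneous, and $g_F=0$ if $F\ge0$. For $F\in\caC$,
\begin{equation}\label{pformula}
\pp(F)=F(0)-\frac1{2\pi}\int g_F(y)|y|^{-3}dy .
\end{equation}
So $\pp$ is homogeneous and superadditive on $\caC$, which gives (ii) and (iii). Finally,
\begin{equation}\label{dz}
\partial_zP_zg_F=P_z(F-p_F),\qquad -2P_z/z\le\partial_zP_z\le P_z/z .
\end{equation}
Integrating the identity in $z$ and using $p_F\ge0$ gives the first part of \eqref{poisson}. The upper bound on the kernel gives the second. \cqfd

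The problem has the following scaling. If $\tilde F(y)=\lambda F(ry)$ with $\lambda,r>0$, then $g_{\tilde F}(y)=\lambda r^{-1}g_F(ry)$. Hence $\caC$ is invariant and $\pp(\tilde F)=\lambda\pp(F)$.

\subsection{Self-affine Gaussian surfaces}

We choose the unit of length so that the largest wavenumber is $1$. For $0<H<1$ we set
$$a=1-H,\qquad S_H(k)=\frac a\pi|k|^{-2H}\one_{|k|\le1},\qquad\text{so that}\quad\int_{|k|\le1/r}S_H=r^{-2a}\quad(r\ge1).$$
A \emph{slope spectrum} is an even measurable function $S\ge0$ bounded by a multiple of some $S_H$. It defines a centred Gaussian surface $h$ with stationary increments and spectral density $S(k)/|k|^2$. For $S=S_H$ this is the usual self-affine spectrum, proportional to $|k|^{-2-2H}$. The field $f=\Lambda h$ is stationary, with
$$\E f(x)f(0)=\int e^{ik\cdot x}S(k)\,dk,\qquad \E f(0)^2=\E|\nabla h(0)|^2=\int S .$$

Almost surely, $h$ is smooth and all its derivatives, of order zero included, have slow growth. So $q+f$ is admissible for every $q>0$. Indeed, a large constant plus $\eps\br x^\beta-h$ is a barrier if $\beta$ is close to $1$ and $\eps$ is small, because $\Lambda\br x^\beta$ is bounded. We set
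$$K=\{q+f\in\caC\},\qquad A(q)=\PP(K),\qquad \nu_q=\text{law of }\pp(q+f)\text{ given }K .$$
A stationary Gaussian field with a spectral density is ergodic. Therefore, almost surely, $A(q)$ is the limiting fraction of a large disc that is in contact, and $\nu_q$ is the distribution of the pressure over the contact set.

\begin{lemma}\label{lem:mean}
For every slope spectrum and every $q>0$, we have $\E\,\pp(q+f)=q$. In particular $A(q)>0$, and the mean of $\nu_q$ is $m(q)=q/A(q)$.
\end{lemma}

\pf Let $F=q+f$. By stationarity, $P_z(p_F-F)(0)$ has expectation $\E\pp(F)-q$. It is bounded in $L^2(\PP)$, since $0\le p_F\le F_+$. By \eqref{dz} and the slow growth of $g_F$, it tends to zero almost surely as $z\to\infty$. \cqfd

\begin{remark}
The least solution is the only stationary one. Let $(g',p')$ be a solution of \eqref{signorini} of slow growth, jointly stationary with $f$. Then $g'\ge g_F$, so $p'\le p_F$ by \eqref{pformula}. The last proof shows that both pressures have mean $q$, so they coincide. Formula \eqref{pformula} at a point of positive pressure then gives $g'=g_F$.
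\end{remark}

Unless stated otherwise, we make the following assumption. The isotropic power law is the case $L=1$.

\medskip
\noindent{\bf Assumption 1.} For given $H_0\in(0,1)$ and $L\ge1$, we have $H_0\le H<1$, $\int S=1$ and $L^{-1}S_H\le S\le LS_H$.
\medskip

The Cameron--Martin space $\caV$ of $f$ consists of the real functions $G(x)=\int_{|k|\le1} e^{ik\cdot x}\hat G(k)\,dk$ with $\|G\|^2=\int|\hat G|^2/S<\infty$. We denote its scalar product by $(\cdot,\cdot)$. The Gaussian variable associated with $G$ is $\xi(G)$; it satisfies $\E\,\xi(G)f(x)=G(x)$.

For $r\ge1$, let $\Pi_r$ be the Fourier projection on $|k|\le1/r$, and let $G^r=G-\Pi_rG$. The coarse field $\Pi_rf$ and the fine field $f^r$ are independent. We have $\int_{|k|>1/r}S|k|^{-2}\le Cr^{2H}$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\int_{|k|\le1/r}|\hat G|\le Cr^{-a}\|G\|,\qquad\int_{|k|>1/r}\frac{|\hat G|}{|k|}\le Cr^{H}\|G\| .
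\end{equation}

We realise $f$ through its independent coordinates in an orthonormal basis of $\caV$. The linear quantities we use are defined on a measurable vector subspace of full measure, and convexity refers to this structure. Besides Dudley's bound and Gaussian isoperimetry \cite{Bog}, we need three results.
\begin{enumerate}
\item[(G1)] \emph{Cameron--Martin formula} \cite{Bog}. For $G\in\caV$, $\ \E\Phi(f+G)=\E[\Phi(f)e^{\xi(G)-\|G\|^2/2}]$. The shift by $G$ adds $(G,G')$ to $\xi(G')$.
\item[(G2)] \emph{Log-concavity} \cite{Bor}. For any Gaussian measure, $\PP(E)\ge\PP(E_0)^{1-t}\PP(E_1)^t$ whenever $E\supset(1-t)E_0+tE_1$. This implies Anderson's inequality: a seminorm of the field is stochastically increasing in the spectrum.
\item[(G3)] \emph{Harg\'e's inequality} \cite{Ha}. Let $E$ be convex with $\PP(E)>0$. Define its barycentre $b\in\caV$ by $(b,G)=\E[\xi(G)|E]$. Then $\E[N(f-b)|E]\le\E N(f)$ for every integrable convex $N\ge0$. For a seminorm this gives
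$$\E[N(f)|E]\le N(b)+\E N(f).$$
\end{enumerate}
In finite dimension, Harg\'e's theorem holds for every log-concave density with respect to the Gaussian measure. The form (G3) follows by applying it to the conditional expectations of $N$ and $\one_E$ given $n$ coordinates, and then using martingale convergence and Fatou's lemma.

\section{The contact cone and its properties}\label{sec2}

We begin with a consequence of the concavity of the pressure.

\begin{lemma}\label{lem:logconc}
For every slope spectrum and every $q>0$,
$$\int s^2\,d\nu_q(s)\le Cm(q)^2,\qquad \nu_q\big([0,\delta m(q))\big)\le2\delta\quad(0<\delta\le1/2).$$
\end{lemma}

\pf By Lemma \ref{lem:det}(ii) and (G2), the function $\Sigma(s)=\nu_q([s,\infty))$ is log-concave on $[0,\infty)$, with $\Sigma(0)=1$. Hence $\Sigma(s)\le\Sigma(s_0)^{s/s_0}$ for $s\ge s_0$. Since $\Sigma(2m)\le1/2$, the first bound follows. Now take $s_0=\delta m$ and write $\Sigma(s_0)=e^{-\lambda}$. Then $m=\int\Sigma\le s_0+s_0/\lambda$, so $1-\Sigma(s_0)\le\lambda\le2\delta$. \cqfd

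Next we construct positive bumps in $\caV$. They must decay slowly, in order to dominate the roughness far from the origin. Fix $\psi$ with $0\le\psi\le\psi(0)=1$ and with $\hat\psi$ smooth and supported in the unit disc. Let $\gamma=1-H^2=a+aH$, and define
$$\phi(y)=\gamma\int_1^\infty\psi(y/s)\,s^{-\gamma-1}ds,\qquad\phi_r(y)=r^{-a}\phi(y/r)=\gamma r^{aH}\int_r^\infty\psi(y/s)\,s^{-\gamma-1}ds .$$

\begin{lemma}\label{lem:bump}
We have $c\br y^{-\gamma}\le\phi(y)\le\phi(0)=1$ and $|\nabla\phi|\le C\phi$. For $R\ge r\ge1$,
$$\Pi_r\phi_r=\phi_r,\qquad\|\Pi_R\phi_r\|\le C(r/R)^{aH},\qquad|\Pi_R\phi_r|\le C(r/R)^{aH}\phi_R .$$
\end{lemma}

\pf The lower bound follows from $\psi(y/s)\ge1/2$ for $s\ge C\br y$. The decay of $\nabla\psi$ gives $|\nabla\phi|\le C\br y^{-1}\le C\phi$. We also have $|\hat\phi_r(k)|\le C\gamma r^{aH}|k|^{\gamma-2}\one_{|k|\le1/r}$. Since $\gamma\le2a$,
$$\|\Pi_R\phi_r\|^2\le C\frac{\gamma^2}ar^{2aH}\int_0^{1/R}t^{2aH-1}dt\le C(r/R)^{2aH}.$$

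For the last bound, split the integral defining $\phi_r$ at $s=R$. The part $s\ge R$ equals $(r/R)^{aH}\phi_R$ and is left unchanged by $\Pi_R$. For $s<R$,
$$\Pi_R[\psi(\cdot/s)](y)=(s/R)^2\int_{|k|\le1}e^{ik\cdot y/R}\hat\psi(sk/R)\,dk .$$
One integration by parts bounds this by $C(s/R)^2\br{y/R}^{-1}$. So the part $s<R$ contributes at most $Cr^{aH}R^{-\gamma}\br{y/R}^{-1}\le C(r/R)^{aH}\phi_R(y)$. \cqfd

We set $\theta=H_0^2$ and $\|v\|_*=\sup_y\br y^{-\theta}|v(y)|$.

\begin{lemma}\label{lem:barrier}
Let $v$ and all its derivatives have slow growth.
\begin{enumerate}
\item[(i)] If $T\ge C\|v\|_*$, then $g_{T\phi+\Lambda v}(y)\le2\|v\|_*\br y^\theta$.
\item[(ii)] If $T\ge C\sum_{i=0}^2\|D^iv\|_*$, then $T\phi+\Lambda v\in\caC$.
\end{enumerate}
\end{lemma}

\pf Splitting the singular integral at distance $\br y/2$ gives $|\Lambda\br y^\theta|\le C\br y^{\theta-1}$. This is at most $C\phi$, because $\theta-1\le-\gamma$. So $\|v\|_*\br y^\theta-v$ is a barrier in (i).

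For (ii), let $n=\sum_{i\le2}\|D^iv\|_*$, and fix $\zeta\in C_c^\infty$ equal to $1$ on the unit disc. Put
$$w(y)=C'n(\br y^\theta-1)-\big[v(y)-v(0)-\zeta(y)\,\nabla v(0)\cdot y\big].$$
The bracket is bounded by $Cn\min(|y|^2,\br y^\theta)$, so $w\ge0$ if $C'$ is large. Moreover $w(0)=0$ and $\Lambda v+\Lambda w\ge-Cn\phi$. \cqfd

We now estimate how far conditioning on contact displaces the surface. For a fixed load $q$ and $t\ge0$, let
$$E_t=\{g_{q+f}(0)\le t\},\qquad\Gamma(t)=\PP(E_t).$$
These sets are convex, and $E_0=K$.

\begin{lemma}\label{lem:bary}
Let $r\ge1$, $t\le r^H$ and $D\ge2$. Suppose that $\Gamma(R^H)\le D(R/r)^a\,\Gamma(t)$ for all $R\ge r$. Then the barycentre $b$ of $E_t$ satisfies
$$\|b^R\|^2\le C\big(\log D+a\log(R/r)\big)\qquad\text{for all }R\ge r.$$
\end{lemma}

\pf Let $G=b^R$ and $\beta=\|G\|$, so that $(b,G)=\beta^2$. By \eqref{cs}, $G=\Lambda v$ with $\|v\|_\infty\le C\beta R^H$. Jensen's inequality, (G1) and Lemma \ref{lem:det}(i) give
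$$e^{\beta^2/2}\le\E\big[e^{\xi(G)-\beta^2/2}\,\big|\,E_t\big]=\frac{\PP(g_{q+f+G}(0)\le t)}{\Gamma(t)}\le\frac{\Gamma((1+C\beta)R^H)}{\Gamma(t)}\le D\Big(\frac Rr\Big)^a(1+C\beta)^{a/H}.$$
Taking logarithms proves the claim. \cqfd

From now on $\mu=\PP(\,\cdot\,|K)$, and $b$ is the barycentre of $K$. We use the scales at which the slope of the coarse field is halved, up to a bounded factor:
$$r_j=2^{j/a},\qquad\beta_j=\|(\Pi_{r_j}-\Pi_{r_{j+1}})b\|,\qquad\bar\beta_j=\sum_{i\ge0}2^{-H|i-j|}\beta_i\qquad(j\ge0).$$

\begin{proposition}\label{prop:bounds}
For $0<q\le1$ and $n\ge1$, we have $c\le m(q)\le C$ and $\sum_{j<n}\bar\beta_j\le Cn$.
\end{proposition}

\pf

\noindent{\bf Step 1: probability of a small gap.} We claim that
\begin{equation}\label{smallgap}
\Gamma(R^H)\le CqR^a\qquad\text{for all }R\ge1 .
\end{equation}
Choose $r\ge1$ at which $r^{-a}\Gamma(r^H)$ is at least half of its supremum. It suffices to prove \eqref{smallgap} for $R=r$. By this choice, Lemma \ref{lem:bary} applies with $t=r^H$ and $D=2$. Let $b'$ be the barycentre of $E=E_{r^H}$.

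Suppose that $G\in\caV$ satisfies $\|G\|\le C$ and $\|\Pi_RG\|\le C(r/R)^{aH}$ for $R\ge r$. Splitting the spectrum at the scales $rr_i$, we get
$$|(b',G)|\le C+C\sum_{i\ge0}\sqrt{i+1}\,2^{-iH}\le C .$$
Hence $\E[|\xi(G)|\,|E]\le C$ by (G3). This applies to $G=\phi_r$. It also applies to the function $G$ for which $\xi(G)=r^a(\overline f_r-P_rf(0))$. Indeed, for that function $\hat G=r^a\lambda(r|k|)S$, where $\lambda(s)=(1-e^{-s})/s-e^{-s}$ and $|\lambda(s)|\le\min(1,1/s)$.

By Markov's inequality, there is $E'\subset E$ with $\PP(E')\ge\PP(E)/2$ on which both variables are bounded by $C$. Let $F=q+f$. Since $g_{F+T\phi_r}\le g_F$, the two inequalities \eqref{poisson} give, on $E'$,
$$P_rp_{F+T\phi_r}(0)\ge TP_r\phi_r(0)-\big(\overline f_r-P_rf(0)\big)-r^{-1}g_F(0)\ge(cT-C)r^{-a}\ge r^{-a}$$
for a suitable constant $T$. By Lemma \ref{lem:mean} and (G1),
$$q=\E P_rp_F(0)=\E\Big[P_rp_{F+T\phi_r}(0)\,e^{-T\xi(\phi_r)-T^2\|\phi_r\|^2/2}\Big]\ge cr^{-a}\PP(E').$$
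This proves \eqref{smallgap}.

\medskip
\noindent{\bf Step 2: the barycentre of $K$.} Since $A(q)\le\Gamma(1)\le Cq$, we have $m=m(q)\ge c$. By \eqref{smallgap}, Lemma \ref{lem:bary} applies with $t=0$, $r=1$ and $D=2+Cm$. Thus
$$\sum_{i<n}\beta_i^2=\|b^{r_n}\|^2\le C\big(\log(2+m)+n\big).$$
On the other hand, Lemma \ref{lem:det}(ii) and \eqref{cs} give
$$m\le q+b(0)\le1+C\sum_{i\ge0}2^{-i}\beta_i\le C\sqrt{\log(2+m)} .$$
Therefore $m\le C$ and $\sum_{i<n}\beta_i^2\le Cn$ for all $n\ge1$. Finally,
$$\sum_{j<n}\bar\beta_j\le C\sum_{i<2n}\beta_i+Cn\sum_{i\ge2n}2^{-Hi/2}\sqrt{i+1}\le Cn .$$
\cqfd

We gather the quantities needed at a given scale in one seminorm. First let
$$M(G)=\inf\{Q>0:\ Q+G\in\caC\text{ and }Q-G\in\caC\}.$$
This is a seminorm, possibly infinite, and $M(G)\le\|G\|_\infty$. Given $r\ge1$, we rescale the coarse and fine fields:
\begin{equation}\label{rescale}
f_0(y)=r^a(\Pi_rf)(ry)=\Lambda h_0(y),\qquad f_1(y)=r^af^r(ry)=\Lambda h_1(y).
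\end{equation}
Here $h_1=\Lambda^{-1}f_1$ is stationary, and $h_0$ is defined up to a constant. We set
$$N_r(f)=M(f_0)+\|f_0\|_*+\sum_{i=1}^3\|D^ih_0\|_*+\|h_1\|_*+|\xi(\phi_r)| .$$

\begin{lemma}\label{lem:tight}
We have $\E N_r(f)\le C$ for all $r\ge1$, and $\E_\mu N_{r_j}(f)\le C(1+\bar\beta_j)$.
\end{lemma}

\pf Proposition \ref{prop:bounds} gives $A(1)\ge c$. If $1+f\in\caC$ and $\|G\|\le t$, then $1+t+f+G\in\caC$, because $\|G\|_\infty\le\|G\|$. Gaussian isoperimetry therefore gives $1-A(1+t)\le Ce^{-ct^2}$. By symmetry, $\E M(f)\le C$. The spectrum of $f_0$ is at most $LS_H\le L^2S$, so $\E M(f_0)\le C$ by Anderson's inequality.

The spectral density of $h_1$ is at most $C|k|^{-2-2H}\one_{|k|>1}$. So each of the stationary fields $v=f_0$, $D^ih_0$, $h_1$ satisfies $\E|v(0)|^2\le C$ and $\E|v(x)-v(0)|^2\le C|x|^{H_0}$. By Dudley's bound and Gaussian concentration, the supremum of $|v|$ on a unit square has bounded moments of every order. Summing a moment of order greater than $2/\theta$ over the squares gives $\E\|v\|_*\le C$. Since $\|\phi_r\|\le C$, the first assertion follows.

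By (G3), it remains to show that $N_{r_j}(b)\le C\bar\beta_j$. We apply \eqref{cs} and Lemma \ref{lem:bump} to each spectral block of $b$. The terms coming from the coarse part are at most $C\sum_{i\ge j}2^{j-i}\beta_i$. The term coming from the fine part is at most $C\sum_{i<j}(r_{i+1}/r_j)^H\beta_i$. Lastly, $|(b,\phi_{r_j})|\le C\sum_{i\ge j}2^{-H(i-j)}\beta_i$. Each sum is at most $C\bar\beta_j$. \cqfd

\section{Small load analysis}\label{sec3}

We call \emph{test function} a $1$-Lipschitz function $\chi$ on $[0,\infty)$ with $\chi(0)=0$. The Wasserstein distance between two probability measures is $W_1(\nu,\nu')=\sup_\chi|\int\chi\,d\nu-\int\chi\,d\nu'|$.

\begin{theorem}\label{thm:main}
Under Assumption 1, there is a probability measure $\nu_0$ on $(0,\infty)$, with mean $m_0\in[c,C]$, such that
$$\lim_{q\to0}W_1(\nu_q,\nu_0)=0,\qquad\lim_{q\to0}\frac{A(q)}q=\frac1{m_0}.$$
For given $H_0$ and $L$, both limits are uniform in $H$ and $S$. In particular \eqref{law} holds as an asymptotic equality, with $\kappa=2/m_0$.
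\end{theorem}

The proof needs one more lemma. Let $r\ge1$, and let $f'$ be an independent copy of $f^r$. We denote probability and expectation over $f'$ alone by $\PP'$ and $\E'$. For a fixed function $B$ and a test function $\chi$, set
$$z_r^\chi(B)=\frac{\E'\chi(\pp(B+f'))}{\PP'(B+f'\in\caC)},$$
with the value $0$ if the denominator vanishes. By independence,
\begin{equation}\label{condexp}
z_r^\chi(q+\Pi_rf)=\E_\mu\big[\chi(\pp(q+f))\,\big|\,\Pi_rf\big].
\end{equation}
The lemma says that, after a large bump is added, the coarse field acts on the fine field like a constant load which does not depend on $q$.

\begin{lemma}\label{lem:regen}
Let $0<\eps<1/200$ and $D\ge1$. There is $T=T(\eps,D,H_0,L)$ with the following property. Let $r\ge1$, $0<q\le r^{-a}$ and $Q=(1+\eps)Tr^{-a}$. If $q+f\in\caC$ and $N_r(f)\le D$, then for every test function $\chi$,
$$\big|z_r^\chi(q+\Pi_rf+T\phi_r)-z_r^\chi(Q)\big|\le C\sqrt\eps\;z_r^{\id}(Q).$$
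\end{lemma}

\pf In Steps 1 to 3 we work in the rescaled variables \eqref{rescale}. Put $B=r^aq+f_0$ and $B_T=B+T\phi$. Then $B+f_1\in\caC$, and $f'=\Lambda h'$ is now an independent copy of $f_1$.

\medskip
\noindent{\bf Step 1: comparison from above.} Since $\phi\le1$ and $M(f_0)\le D$, we have, for $\eps T>1+D$,
\begin{equation}\label{above}
(1+\eps)T-B_T=T(1-\phi)+(\eps T-r^aq-f_0)\in\caC .
\end{equation}

\noindent{\bf Step 2: reduction to a spatial average.} Let $T'=(1-\eps)T$. By Lemma \ref{lem:bump}, there is $\delta=c\eps$ such that $|\tau_x\phi-\phi|\le\eps\phi/2$ for $|x|\le\delta$. For such $x$,
$$B_T-\tau_xB_{T'}\ge\tfrac12\eps T\phi+\Lambda(h_0-\tau_xh_0),\qquad\sum_{i=0}^2\|D^i(h_0-\tau_xh_0)\|_*\le CD .$$
If $T$ is large, Lemma \ref{lem:barrier}(ii) shows that $B_T-\tau_xB_{T'}\in\caC$. Lemma \ref{lem:det}(iii) and the stationarity of $f'$ give
$$\E'\pp(B_T+f')\ge\E'\pp(\tau_xB_{T'}+f')=\E'p_{B_{T'}+f'}(x).$$
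Let $\rho\ge0$ be smooth, of integral one and supported in $|x|\le\delta$. Then
\begin{equation}\label{average}
\E'\pp(B_T+f')\ge\E'\int\rho\,p_{B_{T'}+f'} .
\end{equation}

\noindent{\bf Step 3: local balance of forces.} By Lemma \ref{lem:tight}, the event $\|h'\|_*\le D':=C/\eps$ has probability at least $1-\eps$. We work on this event and write
$$B_{T'}+f'=(B+f_1)+\big(T'\phi+\Lambda(h'-h_1)\big).$$
For large $T$, Lemmas \ref{lem:det}(i) and \ref{lem:barrier}(i) give $g_{B_{T'}+f'}\le g_{B+f_1}+2(D+D')\br y^\theta$. Since $B+f_1\in\caC$, inequality \eqref{poisson} gives
$$P_1g_{B+f_1}(0)\le1+\int_0^1P_sf_0(0)\,ds+h_1(0)-P_1h_1(0)\le CD .$$
We also have $|\Lambda\rho|\le C(\eps)P_1$. Therefore
$$\int\rho\,p_{B_{T'}+f'}=\int\rho B_{T'}+\int(h'+g_{B_{T'}+f'})\,\Lambda\rho\ge(1-2\eps)T-C(\eps,D).$$
Outside the event the integral is nonnegative. With \eqref{average}, we obtain, for large $T$,
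\begin{equation}\label{below}
\E'\pp(B_T+f')\ge(1-4\eps)T .
\end{equation}

\noindent{\bf Step 4: conditional distributions.} We return to the original variables. Let $X^-$ and $K^-$ be the pressure at the origin and the contact event for $q+\Pi_rf+T\phi_r+f'$. Let $X^+$ and $K^+$ be those for $Q+f'$, and put $\ell=z_r^{\id}(Q)=\E'[X^+|K^+]$.

By \eqref{above}, $K^-\subset K^+$ and $X^-\le X^+$. By Lemma \ref{lem:mean}, $\E'X^+=Q$. So \eqref{below} gives
$$\E'[X^+-X^-\,|\,K^+]\le5\eps\ell .$$
On $K^+\setminus K^-$ we have $X^-=0$. Lemma \ref{lem:logconc} and Markov's inequality then give
$$\PP'(K^+\setminus K^-\,|\,K^+)\le\PP'(X^+<\sqrt\eps\,\ell\,|\,K^+)+5\sqrt\eps\le7\sqrt\eps\le\tfrac12 .$$
The two quantities to be compared are $\E'[\chi(X^-)|K^+]/\PP'(K^-|K^+)$ and $\E'[\chi(X^+)|K^+]$. The last two estimates show that they differ by at most $C\sqrt\eps\,\ell$. \cqfd

\noindent{\bf Proof of Theorem \ref{thm:main}:} Fix a small $\eps>0$ and a test function $\chi$. We shall choose $T$, then an integer $l$, then an integer $n\ge l$, all depending only on $\eps$, $H_0$ and $L$. The constants $C$ do not depend on these choices. Let $q\le2^{-n}$.

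\medskip
\noindent{\bf Step 1: good scales.} Set $Z_j^\chi(f)=z^\chi_{r_j}(q+\Pi_{r_j}f)$. By \eqref{condexp}, this is a reverse martingale under $\mu$. It is bounded by $C$ in $L^2(\mu)$, by Lemma \ref{lem:logconc} and Proposition \ref{prop:bounds}. Its increments are orthogonal, so
$$\sum_{j\ge0}\E_\mu(Z_j^\chi-Z_{j+l}^\chi)^2\le Cl .$$
By this bound and Proposition \ref{prop:bounds}, at least three quarters of the indices $0\le j<n$ satisfy
\begin{equation}\label{good}
\bar\beta_j+\bar\beta_{j+l}\le C,\qquad\E_\mu(Z_j^\chi-Z_{j+l}^\chi)^2+\E_\mu(Z_j^{\id}-Z_{j+l}^{\id})^2\le Cl/n .
\end{equation}
We call these indices \emph{good for $q$}. Fix one of them, and put $r=r_j$ and $R=r_{j+l}$. Note that $q\le r^{-a}$.

By Lemma \ref{lem:tight}, there is $D=C/\eps$ such that $\mathcal G=K\cap\{N_r(f)\le D\}$ has $\mu(\mathcal G)\ge1-\eps$. Take $T$ and $Q$ from Lemma \ref{lem:regen}, and set
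$$G=T\phi_r,\qquad\ell_j^\chi=z_r^\chi(Q).$$
\emph{The number $\ell_j^\chi$ does not depend on $q$.} Since $\Pi_rG=G$, Lemma \ref{lem:regen} says that
\begin{equation}\label{s1}
|Z_j^\chi(f+G)-\ell_j^\chi|\le C\sqrt\eps\,\ell_j^{\id}\qquad\text{on }\mathcal G .
\end{equation}

\noindent{\bf Step 2: from scale $r$ to scale $R$.} If $f-G\in\mathcal G$, then $f\in K$, because $G\ge0$. In that case also $\xi(G)\le TD+\|G\|^2$. So (G1) gives, for every measurable set $U$,
$$\mu\big(\mathcal G\cap\{f+G\in U\}\big)\le e^{TD+CT^2}\mu(U).$$
Take $U=\{|Z_j^\chi-Z_{j+l}^\chi|>\eps\}$. By \eqref{good}, $\mu(U)\le Cl/(n\eps^2)$. Once $l$ is fixed in Step 3, we choose $n$ so large that the right-hand side above is at most $\eps$. With \eqref{s1} we get
\begin{equation}\label{s2}
\mu\Big(|Z_{j+l}^\chi(f+G)-\ell_j^\chi|>C\sqrt\eps\,(1+\ell_j^{\id})\Big)\le2\eps .
\end{equation}

\noindent{\bf Step 3: removal of the bump.} Let $V=\Pi_RG$, so that $Z^\chi_{j+l}(f+G)=Z^\chi_{j+l}(f+V)$. Put $\delta=CT2^{-lH_0}$, and take $l$ large enough that $\delta\le1$. Lemma \ref{lem:bump} gives
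$$|V|\le\delta\phi_R,\qquad\|V\|\le\delta,\qquad|(b,V)|\le\delta\bar\beta_{j+l}.$$
By \eqref{good}, (G3) and Lemma \ref{lem:tight}, we have $\E_\mu|\xi(V)|\le C\delta$ and $\E_\mu|\xi(\phi_R)|\le C$.

Under $\mu$, the laws of $f$ and $f+V$ have the densities
$$\frac{\one_\caC(q+f)}{A(q)}\qquad\text{and}\qquad\frac{\one_\caC(q+f-V)}{A(q)}\,e^{\xi(V)-\|V\|^2/2}$$
with respect to $\PP$. Both indicators are at least $\one_\caC(q+f-\delta\phi_R)$. We apply (G1) with the shift $\delta\phi_R$, and then Jensen's inequality. This shows that the integral of the smaller of the two densities is at least
$$\E_\mu\exp\big(-\delta|\xi(\phi_R)|-|\xi(V)|-C\delta^2\big)\ge e^{-C\delta}.$$
So the two laws differ by at most $C\delta$ in total variation. We fix $l$ so that $C\delta\le\eps$. Then \eqref{s2} becomes
\begin{equation}\label{s3}
\mu\Big(|Z_{j+l}^\chi-\ell_j^\chi|>C\sqrt\eps\,(1+\ell_j^{\id})\Big)\le3\eps .
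\end{equation}

\noindent{\bf Step 4: comparison of two loads.} By \eqref{good}, estimate \eqref{s3} holds also with $\chi=\id$. Since $\mu(Z^{\id}_{j+l}\le2m(q))\ge1/2$ and $\eps$ is small, it follows that $|\ell_j^\chi|\le\ell_j^{\id}\le C$. The $L^2$ bound on $Z^\chi_{j+l}$ and \eqref{s3} now give
\begin{equation}\label{s4}
\E_\mu|Z_{j+l}^\chi-\ell_j^\chi|\le C\sqrt\eps,\qquad\text{hence}\qquad\Big|\int\chi\,d\nu_q-\ell_j^\chi\Big|\le C\sqrt\eps .
\end{equation}

Let $q,q'\le2^{-n}$. Some index $j<n$ is good for both loads. So $\int\chi\,d\nu_q$ and $\int\chi\,d\nu_{q'}$ differ by at most $C\sqrt\eps$. As $n$ does not depend on $\chi$, we obtain $W_1(\nu_q,\nu_{q'})\le C\sqrt\eps$.

The metric $W_1$ is complete, so $\nu_q$ has a limit $\nu_0$. The convergence is uniform because $n$ depends only on $\eps$, $H_0$ and $L$. The means $q/A(q)$ converge to $m_0$, which lies in $[c,C]$ by Proposition \ref{prop:bounds}. By Lemma \ref{lem:logconc}, $\nu_0$ has no mass at $0$. \cqfd

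Conditioning \eqref{s4} on a still coarser field gives a further consequence, which we use next:
\begin{equation}\label{forget}
\E_\mu\Big|\E_\mu\big[\pp(q+f)\,\big|\,\Pi_Rf\big]-m_0\Big|\longrightarrow0\qquad\text{as }q\to0\text{ and }R\to\infty,
\end{equation}
with no relation imposed between $q$ and $R$.

Measured and simulated spectra follow the power law only above a wavenumber $k_0$. Below it they are cut off or replaced by a plateau. This does not change the coefficient.

\begin{theorem}\label{thm:roll}
Let $S$ satisfy Assumption 1 and let $L'>0$. Consider the slope spectra $S'\le S$ that coincide with $S$ for $|k|>k_0$, where
\begin{equation}\label{rollcond}
k_0^{1-H}\le L'q .
\end{equation}
Let $A'$ be the contact fraction for $S'$. Then $A'(q)/q\to1/m_0$ as $q\to0$, uniformly over these spectra.
\end{theorem}

Here $\int S'\to1$, so it makes no difference whether $S'$ is normalised. In physical units, fix the amplitude of the spectrum, the roll-off and $\bar p>0$, and let the upper cut-off $k_1$ tend to infinity. After normalisation, both sides of \eqref{rollcond} are of order $k_1^{-(1-H)}$. So this fractal limit is covered.

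\medskip
\pf We first check that $\PP(M(f)<t)>0$ for every $t>0$. By Lemma \ref{lem:tight}, $\E M(\Pi_rf)\le Cr^{-a}$. So $M(\Pi_rf)<t/2$ with positive probability if $r$ is large. By Lemma \ref{lem:barrier}(ii) and $\phi\le1$, we have $M(f^r)\le C\sum_{i\le2}\|D^i\Lambda^{-1}f^r\|_*$. The field $\Lambda^{-1}f^r$ is a centred Gaussian element of the separable Banach space of $C^2$ functions $v$ with $D^iv=o(\br y^\theta)$ for $i\le2$. Every ball around zero therefore has positive probability. The claim follows by independence.

Let $R=(L'q)^{-1/a}$. Write $f=f'+f''$, where $f'$ and $f''$ are independent with spectra $S'$ and $S-S'$. Fix $\eps\in(0,1/2)$, let $s$ be one of the two numbers $q/(1\pm\eps)$, and put
$$E=\{M(f'')<\eps s\}.$$
The spectrum of $R^af''(R\,\cdot)$ is at most $L^2S$. By Anderson's inequality, $\PP(E)\ge\PP(M(f)<\eps/(2LL'))$. This bound is positive and does not depend on $q$ or $S'$.

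The field $f^R$ is independent of $(\Pi_Rf,f'')$. So \eqref{forget} at the load $s$, together with $A(s)\le Cq$, gives
$$\E\big[\pp(s+f)\,\big|\,E\big]-m_0\,\PP\big(s+f\in\caC\,\big|\,E\big)=o(q).$$
On $E$ we have $\eps s\pm f''\in\caC$. By Lemma \ref{lem:det}(iii), the values of $\pp$ and $\one_\caC$ at $s+f$ then lie between their values at $(1-\eps)s+f'$ and at $(1+\eps)s+f'$. The field $f'$ is independent of $E$, and Lemma \ref{lem:mean} applies to it. Hence
$$m_0A'((1-\eps)s)\le(1+\eps)s+o(q),\qquad m_0A'((1+\eps)s)\ge(1-\eps)s-o(q).$$
Take $s=q/(1-\eps)$ in the first inequality and $s=q/(1+\eps)$ in the second. Then let $q\to0$ and $\eps\to0$. \cqfd

\section{\textit{A priori} error analysis of Persson's formula}\label{sec4}

The first result of this section does not use Assumption 1. Let $S$ be any slope spectrum with $\int S=1$, and put
$$\alpha=\sup_{\rho>0}\int_{\rho<|k|\le2\rho}S,\qquad\eta=\sqrt{\alpha\log(2/\alpha)} .$$
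For $0<t\le1$, choose $z(t)\ge1$ with $\int_{|k|\le1/z(t)}S=t$. Then $W(t)=\Pi_{z(t)}f(0)$ is a standard Brownian motion, of which we take a continuous version. Thus $q+W(t)$ is the pressure of complete contact seen at increasing resolution. Persson's theory replaces the true pressure by this process absorbed at zero:
$$X_q=(q+W(1))\,\one\big\{\textstyle\min_{[0,1]}W\ge-q\big\}.$$
By the reflection principle, $X_q$ has the density
\begin{equation}\label{density}
\frac1{\sqrt{2\pi}}\Big(e^{-(s-q)^2/2}-e^{-(s+q)^2/2}\Big)\le Cs
\end{equation}
on $s>0$. Moreover $\E X_q=q$ and $\PP(X_q>0)=\erf(q/\sqrt2)$, which is \eqref{persson}.

\begin{theorem}\label{thm:apriori}
There is an absolute constant $C$ such that, for every such spectrum and every $q>0$,
$$\E\big|\pp(q+f)-X_q\big|\le C\eta,\qquad\big|A(q)-\erf(q/\sqrt2)\big|\le C\eta^{2/3}.$$
\end{theorem}

\pf All constants in this proof are absolute. We write $p=\pp(q+f)$.

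\medskip
\noindent{\bf Step 1: a necessary condition for contact.} On $K$, inequality \eqref{poisson} gives $q+\overline f_z\ge0$ for all $z$. The Fourier multiplier of $\overline f_z$ is $(1-e^{-z|k|})/(z|k|)$. Summing over octaves, we get
$$\E\big(\overline f_z-\Pi_zf(0)\big)^2\le\int\min\Big(z|k|,\frac1{z|k|}\Big)^2S(k)\,dk\le C\alpha .$$
Let $n=\lceil1/\alpha\rceil$, $t_i=i/n$ and $d=C_1\eta$. Let $\Omega$ be the event that $|\overline f_{z(t_i)}-W(t)|\le d$ for all $1\le i\le n$ and all $t\in[t_{i-1},t_i]$. Gaussian tail bounds give $\PP(\Omega^c)\le Cne^{-cd^2/\alpha}\le\alpha^2$ if $C_1$ is large. On $K\cap\Omega$ we have $\min W\ge-q-d$. Therefore
$$A(q)\le\erf\big((q+d)/\sqrt2\big)+\alpha^2\le\erf(q/\sqrt2)+C\eta .$$

\noindent{\bf Step 2: use of the mean pressure.} Since $p\le(q+W(1))\one_K$, Step 1 shows that $p\le X_{q+d}$ on $\Omega$. The same inequality holds whenever $\min W\ge-q$. In the remaining case, $p\le(q+W(1))_+\le2\max|W|$. So the Cauchy--Schwarz inequality gives $\E(p-X_{q+d})_+\le C\alpha$.

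By Lemma \ref{lem:mean}, $\E(X_{q+d}-p)=d$. Hence $\E|X_{q+d}-p|\le d+C\alpha$. We also have $X_{q+d}\ge X_q$, and their means differ by $d$. This proves the first estimate.

Finally, for $\delta>0$, the bound \eqref{density} and Markov's inequality give
$$\erf(q/\sqrt2)-A(q)\le\PP(X_q>0,\ p=0)\le C\delta^2+C\eta/\delta .$$
We take $\delta=\eta^{1/3}$. \cqfd

An absolute error bound says nothing about $\kappa$, since $A(q)$ itself tends to zero with $q$. The uniformity in Theorem \ref{thm:main} supplies what is missing.

\begin{theorem}\label{thm:persson}
Fix $L$ and let $H\to1$. Uniformly over the spectra that satisfy Assumption 1,
$$\sup_{q>0}\left|\frac{A(q)}{\erf(q/\sqrt2)}-1\right|\longrightarrow0,\qquad\kappa\longrightarrow\sqrt{\frac8\pi},$$
and $\nu_0$ converges in $W_1$ to the Rayleigh distribution $se^{-s^2/2}\,ds$.
\end{theorem}

\pf Let $\nu_q^P$ be the law of $X_q$ given $X_q>0$. Its mean is $q/\erf(q/\sqrt2)$. By \eqref{density}, as $q\to0$ it converges in $W_1$ to the Rayleigh distribution $\nu_0^P$, whose mean is $\sqrt{\pi/2}$.

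Let $\eps>0$. By Theorem \ref{thm:main} with $H_0=1/2$, there is $q_0>0$, independent of $H\ge1/2$ and $S$, such that
$$W_1(\nu_q,\nu_{q_0})+W_1(\nu_q^P,\nu^P_{q_0})\le\eps\qquad\text{for }0\le q\le q_0 .$$
Assumption 1 gives $\alpha\le L(1-4^{-a})$, which tends to zero as $H\to1$. By Theorem \ref{thm:apriori}, $A(q)/\erf(q/\sqrt2)\to1$ uniformly for $q\ge q_0$, and $W_1(\nu_{q_0},\nu^P_{q_0})\to0$.

So, for $H$ close to $1$, we have $W_1(\nu_q,\nu_q^P)\le2\eps$ for $0\le q\le q_0$. Comparing the means for $q>0$ gives the relative estimate at small loads. The case $q=0$ gives the limit of $\nu_0$, and with it that of $\kappa=2/m_0$. \cqfd

\section*{Conclusions}

For the Signorini problem of a half-space on a self-affine Gaussian surface, the real contact area is asymptotically proportional to the load. The coefficient $\kappa$ is therefore a well-defined target for computation. For a fixed power law, and within the range \eqref{rollcond}, any drift of the area--load ratio with the load or with the breadth of the spectrum disappears in the limit. Persson's area formula and pressure distribution are the exact limits as $H\to1$.

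The proof gives no closed form for $\kappa$ when $H<1$, and no rate in Theorem \ref{thm:main} that would be useful in practice. It also leaves aside loads far below the range \eqref{rollcond}. There the contacts are expected to be isolated Hertzian spots, as in \cite{BGT}.

\end{document}
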